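\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{pf}{\par\noindent{\bf Proof :} }{\hfill$\square$\par\medskip}
\newcommand{\ls}{\leqslant}
\newcommand{\rs}{\geqslant}
\newcommand{\les}{\lesssim}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\epsilon}
\newcommand{\dope}{\mathcal{D}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Ric}{\mathrm{Ric}}

\title{An elementary proof of the integral breakdown criterion for asymptotically flat vacuum spacetimes}
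\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Parlongue proved that an asymptotically flat vacuum spacetime can be continued, together with its maximal foliation, as long as the lapse $n$ is bounded from below and $k$ and $\nabla\log n$ belong to $L^2_tL^\infty_x$. The known proofs of this criterion and of its variants rest on a parametrix and on the geometry of rough null hypersurfaces. We give a proof whose only tools, besides the classical local existence theorem, are integration by parts and the inequalities of H\"older, Sobolev and Gronwall. We add a cubic term to the first order Bel-Robinson energy. The only dangerous error that remains is quadratic in the magnetic part $H=\curl k$ of the curvature, and it is controlled by interpolation. The proof requires only that $nk$ and $\nabla n$ belong to $L^1_tL^\infty_x$, with no lower bound on the lapse.
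\end{abstract}

\tableofcontents

\section{Continuation of maximal foliations :}

\subsection{Introduction :}

Let $(\mathbf M,\bg)$ be a smooth solution of the Einstein vacuum equations $\mathbf{Ric}(\bg)=0$ in dimension $3+1$. A \emph{normal maximal foliation} is a splitting of $\mathbf M$ as the product of a time interval and a $3$-manifold $\Sigma$ such that
$$\bg=-n^2dt^2+g(t),$$
the leaves $\Sigma_t$ have zero mean curvature, and the lapse $n>0$ tends to $1$ at infinity on each leaf. We write $\bT=n^{-1}\partial_t$ for the unit normal and $\bD$, $\bR$ for the connection and curvature of $\bg$. The connection, Ricci tensor and scalar curvature of $g$ are $\nabla$, $\Ric$ and $R$. The second fundamental form is $k(X,Y)=-\bg(\bD_X\bT,Y)$, and $k^2$ is its matrix square. The constraint, evolution and lapse equations read :
\begin{gather}
\tr k=0,\qquad \dv k=0,\qquad R=|k|^2,\label{constr}\\
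\partial_tg=-2nk,\qquad \partial_tk=-\nabla^2n+n(\Ric-2k^2),\label{evol}\\
\Delta n=|k|^2n.\label{lapse}
\end{gather}
The initial data $(\Sigma,g_0,k_0)$ are \emph{asymptotically flat} if the complement of a compact set is diffeomorphic to the exterior of a ball of $\mathbb R^3$, on which $g_0=(1+M/r)\delta+o_4(r^{-3/2})$ and $k_0=o_3(r^{-5/2})$.

Let $d$ be the distance to a fixed point of $\Sigma$ and let $\s=(1+d^2)^{1/2}$. We denote by $\|\cdot\|_p$ the $L^p$ norm on a leaf, and by $H_{m,s}$ the weighted Sobolev space with norm
$$\|U\|_{m,s}=\sum_{j=0}^m\|\s^{s+j}\nabla^jU\|_2 .$$
Let $I(g)$ be the isoperimetric constant, that is the supremum of $\mathrm{Vol}(\Omega)/\mathrm{Area}(\partial\Omega)^{3/2}$ over bounded smooth domains, and set
$$N(t)=\|\Ric\|_{2,1}+\|k\|_{3,1}\qquad\text{on }\Sigma_t .$$
Our starting point is Choquet-Bruhat's local existence theorem \cite{cb}, in the maximal gauge version of Christodoulou and Klainerman \cite[Theorem 10.2.2]{ck}. We take it in the form in which it is used in \cite[Theorem 1.1.1 and \S1.10]{pa}, where the lifespan depends only on a bound for the quantities in the hypotheses.

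\begin{thm}[Local existence]\label{local}
Let $(\Sigma,g_0,k_0)$ be a smooth solution of \eqref{constr}, with $\Sigma$ diffeomorphic to $\mathbb R^3$, $g_0$ complete and $I(g_0)+N(0)\ls A<\infty$. There is $\tau=\tau(A)>0$ such that these data have a unique smooth development with a normal maximal foliation over $[0,\tau]$. Moreover $N$ is bounded on $[0,\tau]$.
\end{thm}

Klainerman and Rodnianski \cite{kr} showed that a solution continues as long as $k$ and $\nabla\log n$ stay bounded. They wrote the proof for compact leaves of constant mean curvature (CMC), and suggested that square integrability in time should be enough. For maximal foliations this is the main theorem of Parlongue \cite[Theorem 1.1.4]{pa} :

\begin{thm}[Parlongue]\label{parl}
Consider a globally hyperbolic development of asymptotically flat data satisfying the hypotheses of Theorem \ref{local}, with a normal maximal foliation over $[0,t_1[$, $t_1<\infty$. Assume that $\Sigma_0$ is covered by finitely many charts in which $g_0$ is uniformly equivalent to the Euclidean metric, and that
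\begin{align*}
a)&\quad \int_{\Sigma_0}|\bR|^2\ls\Delta_0,\\
b)&\quad n^{-1}\ls\Delta_1\ \text{ on }[0,t_1[\times\Sigma,\\
c)&\quad \int_0^{t_1}\big(\|k\|_\infty+\|\nabla\log n\|_\infty\big)^2\,n\,dt\ls\Delta_2 .
\end{align*}
Then the spacetime and its maximal foliation extend past $t_1$.
\end{thm}

We shall prove the following statement, which contains it.

\begin{thm}[Main theorem]\label{main}
Consider a development of asymptotically flat data satisfying the hypotheses of Theorem \ref{local}, with a normal maximal foliation over $[0,t_1[$, $t_1<\infty$. Assume that
\begin{equation}\label{hyp}
\int_0^{t_1}P(t)\,dt<\infty,\qquad\text{where }P(t)=\|nk\|_{\infty}+\|\nabla n\|_{\infty}.
\end{equation}
Then $N$ is bounded on $[0,t_1[$, and the spacetime and its maximal foliation extend past $t_1$.
\end{thm}

\subsection{Remarks on the theorems and on earlier proofs :}

The maximum principle applied to \eqref{lapse} gives $0<n\ls1$, so that $P\ls\|k\|_\infty+\|\nabla\log n\|_\infty$. Under $b)$ and $c)$ we get $\int_0^{t_1}P\ls(t_1\Delta_1\Delta_2)^{1/2}$. Thus Theorem \ref{main} implies Theorem \ref{parl}.

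Anderson's criterion \cite{an} assumes a pointwise bound on $\bR$. The proofs in \cite{kr} and \cite{pa} produce such a bound by means of the Kirchhoff-Sobolev parametrix. They must therefore control the radius of injectivity and the Ricci coefficients of null cones by the curvature flux, which calls for harmonic coordinates, a geometric Littlewood-Paley theory and sharp trace theorems. The region near infinity is treated in \cite{pa} by the exterior stability theorem of \cite{kn}. Within the same framework Wang \cite{wa} reached the exponent $1$ in time for CMC foliations, and noted that her method applies to maximal ones. The exponent in \eqref{hyp} is thus due to her. Vazquez and Mondal \cite{vm} gave another proof of the criterion of \cite{kr}, based on Friedlander's parametrix and again on bounds for the radius of injectivity. Such criteria also follow from the much deeper bounded $L^2$ curvature theorem \cite{krs}. We use none of these results.

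Here is the idea, with the weights left out. It is well known that \eqref{hyp} bounds $\|\bR\|_2$. The difficulty is the next norm $X=\|\bD\bR\|_2$, since the estimates beyond it are linear. The energy identity for $X^2$ contains a term $\int\bR*\bR*\bD\bR$. The Sobolev inequality bounds it by $X^{5/2}$, which is too large for Gronwall's lemma. Split $\bR$ into its electric and magnetic parts $E$ and $H$, and denote the derivative along $\bT$ by a prime. For reasons of symmetry the integrand is a combination of
$$\tr(E^2E'),\qquad \tr(EHH'),\qquad \tr(H^2E').$$
Up to the time derivatives of $\tr E^3$ and $\tr(EH^2)$, only the last of these is present. The integrals of the two cubic expressions are $O(X^{3/2})$, so they can be moved into the energy. Finally $H=\curl k$, and one integration by parts gives $\|H\|_4^2\les\|k\|_\infty\|\nabla H\|_2$. The remaining error is therefore $O(\|k\|_\infty X^2)$, and Gronwall's lemma applies.

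Each ingredient has a history. The electric-magnetic form of the Bianchi equations and the Hodge identities come from \cite{ck}. The comparison of the metrics $g(t)$ and the $L^2$ bounds for $\bR$ and $\nabla k$ are as in \cite{kr,pa}, and we prove them again below. The Bel-Robinson energy of $\bD_\bT\bR$ was used by Andersson and Moncrief \cite{am} and by Reiris \cite{re}. An energy of the same order containing $\int|\bR|^3$ appears, for a different problem, in the work of Chen and Wu \cite{cw}. Cancelling error terms by a cubic correction is the method of normal forms and modified energies \cite{sh,hitw}. The $L^4$ bound for $H$ is a variant of the Gagliardo-Nirenberg inequality. The observation that these combine to close the estimate for $X$ is, to our knowledge, new.

The estimate for $X$ is stated in Subsection \ref{s:key} and proved in Section \ref{s:two}. The rest of the present section deduces the main theorem from it.

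\subsection{Geometric control and the basic energy estimate :}\label{s:basic}

Everywhere except in Subsection \ref{s:concl} we assume, in addition to the hypotheses of Theorem \ref{main}, that the solution is \emph{regular}, meaning that $N$ is bounded on compact subintervals of $[0,t_1[$. This assumption will be removed in Subsection \ref{s:concl}.

The constants in $\les$ and $O(\cdot)$ do not depend on $t\in[0,t_1[$, nor on the arbitrary tensors in the lemmas. All tensors are smooth. They may be complex, in which case $\langle\cdot,\cdot\rangle$ is the real part of the Hermitian product. We write $U*V$ for any linear combination with constant coefficients of contractions, by $g$ and its volume form $\e$, of the real and imaginary parts of $U$ and $V$. Spacetime tensors are measured in an orthonormal frame $e_0=\bT,e_1,e_2,e_3$. We set $\Pi=(nk,\nabla n)$. Since $\bD_a\bT=-k_{ab}e_b$ and $\bD_\bT\bT=\nabla\log n$, we have $n|\bD\bT|\les|\Pi|\ls P$.

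\subsubsection{Sobolev inequalities :}

By \eqref{evol} and \eqref{hyp} the metrics $g(t)$ are uniformly equivalent to $g_0$. Hence they are complete, $I(g(t))\les1$, and their weights $\s$ are uniformly comparable. From now on $\s$ is the weight of $g_0$. It is independent of $t$, and $|\nabla\s|\les1$. The volume form is also independent of $t$, because $\tr k=0$.

For scalar functions we have, uniformly in $t$,
\begin{equation}\label{sob}
\|f\|_6\les\|\nabla f\|_2\quad(f\text{ of compact support}),\qquad \|f\|_\infty\les\|f\|_6+\|\nabla f\|_6 .
\end{equation}
Indeed, for $g_0$ the first inequality follows from $I(g_0)<\infty$. The second is Morrey's inequality on coordinate balls, which can be chosen uniformly by asymptotic flatness. Both pass to uniformly equivalent metrics.

We shall use the cut-off functions $\phi_\lambda=(1-\s/\lambda)_+$. They increase to $1$ as $\lambda\to\infty$, while $\s|\nabla\phi_\lambda|$ is bounded and tends to $0$ pointwise. In particular $\int\phi_\lambda\dv J\to0$ whenever $J/\s$ is integrable. For a regular solution this justifies the integrations by parts in which no cut-off is displayed.

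\begin{lem}\label{prod}
i) $\|\s^sU\|_3+\|\s^{s+1}U\|_6\les\|U\|_{1,s}$ and $\|\s^{s+1}U\|_\infty\les\|U\|_{2,s}$.

ii) If $m\ls\min(p,q)$ and $p+q\rs m+2$, then $\|U*V\|_{m,s+s'+1}\les\|U\|_{p,s}\|V\|_{q,s'}$.

iii) Let $0\ls f\ls1$ and $\|\nabla f\|_{2,0}\les1$. Then $\|fU\|_{m,s}\les\|U\|_{m,s}$ for $m\ls2$. If moreover $f\gtrsim1$, the reverse inequality holds too.
\end{lem}
\begin{pf}
For i), apply \eqref{sob} to $\phi_\lambda\s^{s+1}|U|$ and to $\s^{s+1}|U|$, using $|\nabla|U||\ls|\nabla U|$, and interpolate $L^3$ between $L^2$ and $L^6$. The case $m=0$ of ii) follows by H\"older's inequality, and the general case by the Leibniz rule. By ii), for $j=1,2$,
$$\|\nabla^j(fU)-f\nabla^jU\|_{0,s+j}\les\|\nabla f\|_{2,0}\|U\|_{j-1,s}.$$
Both parts of iii) follow by induction on $m$.
\end{pf}

\subsubsection{Bianchi equations :}

We let $\dv$ and $\curl$ act on the first index of a tensor $V=V_{a\dots}$ on the leaves :
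$$\dv V=\nabla^aV_{a\dots},\qquad(\curl V)_{a\dots}=\e_a{}^{bc}\nabla_bV_{c\dots},\qquad\dope V=(\dv V,\curl V).$$
In $\nabla V$ the new index is placed last. In dimension three $\Ric$ determines the curvature, so
\begin{equation}\label{comm}
\dope\nabla V=\nabla\dope V+\Ric*V,\qquad\partial_t\nabla V=\nabla\partial_tV+\nabla(nk)*V.
\end{equation}

A Weyl field $\bU$ is a traceless spacetime tensor with the symmetries of a curvature tensor. It is determined by the two symmetric traceless tensors
$$E_{ab}=\bU_{0a0b},\qquad H_{ab}=\tfrac12\e_{bcd}\bU_{0acd},$$
through $\bU_{0acd}=\e_{cdb}H_{ab}$ and $\bU_{abcd}=-\e_{abl}\e_{cdm}E_{lm}$. Put $[\bU]=E+\ii H$. The expression of $\bD\bT$ gives
\begin{equation}\label{proj}
\partial_t[\bU]=n[\bD_\bT\bU]+\Pi*[\bU],\qquad\nabla_a[\bU]=[\bD_a\bU]+k*[\bU].
\end{equation}
Let $\bJ_{\beta\gamma\delta}=\bD^\alpha\bU_{\alpha\beta\gamma\delta}=-\bD_0\bU_{0\beta\gamma\delta}+\bD_c\bU_{c\beta\gamma\delta}$. Taking $\beta=a$ we find, as in \cite[Chapter 7]{ck},
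\begin{equation}\label{weyl}
[\bD_\bT\bU]_{ab}=\big(\ii\curl[\bU]+k*[\bU]\big)_{ab}-\bJ_{a0b}-\tfrac{\ii}{2}\e_{bcd}\bJ_{acd}.
\end{equation}

From now on $W=E+\ii H$ stands for $[\bR]$. The Gauss and Codazzi equations are
\begin{equation}\label{gc}
E=\Ric-k^2,\qquad H=\curl k .
\end{equation}
In particular $\|W\|_{2,1}$ is locally bounded in time. In vacuum $\bR$ is divergence free. Hence \eqref{proj}, \eqref{weyl} and the components $\beta=0$ of $\bJ=0$ give
\begin{equation}\label{bianchi}
\partial_tW=\ii n\curl W+\Pi*W,\qquad\dv W=k*W.
\end{equation}

\subsubsection{Energy estimate :}

Consider a complex covariant tensor $U=A+\ii B$ solving
\begin{equation}\label{max}
\partial_tU=\ii n\curl U+F.
\end{equation}
Set $(A\times B)^a=\e^{abc}A_b\cdot B_c$, where the dot contracts the remaining indices. Since $\dv(A\times B)=\langle\curl A,B\rangle-\langle A,\curl B\rangle$, we have
\begin{equation}\label{enid}
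\partial_t|U|^2=2\dv(nA\times B)+\Pi*U*U+2\langle U,F\rangle .
\end{equation}

\begin{lem}\label{en0}
Let $U$ solve \eqref{max}, with $\|U\|_{0,s-1}$ locally bounded in time. Then
$$\|U(t)\|_{0,s}\les\|U(0)\|_{0,s}+\int_0^t\|F\|_{0,s}.$$
\end{lem}
\begin{pf}
Let $w=\s^se^{-\eta\s}$ with $0<\eta\ls1$, so that $|\nabla w|\les w$ uniformly in $\eta$. Multiplying \eqref{enid} by $w^2$ and integrating, we get
$$\|wU(t)\|_2^2\ls\|wU(0)\|_2^2+C\int_0^t\Big((1+P)\|wU\|_2^2+\|wU\|_2\|wF\|_2\Big).$$
Apply Gronwall's lemma and let $\eta\to0$.
\end{pf}

\subsection{Hodge systems and first estimates for $k$ and $n$ :}\label{s:hodge}

For any real tensor $V$ we have $|\nabla V|^2-|\curl V|^2=\nabla_aV_b\cdot\nabla_bV_a$. Moving the two derivatives by the Leibniz rule gives
\begin{equation}\label{hodge}
|\nabla V|^2+V_b\cdot[\nabla_a,\nabla_b]V_a=|\dope V|^2+\dv(V*\nabla V).
\end{equation}

\begin{prop}\label{zero}
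We have
$$\|\s W\|_2+\|\s k\|_2+\|\s\nabla k\|_2+\|\s k\|_6+\|\s\Ric\|_2+\|\nabla n\|_2\les1 .$$
\end{prop}
\begin{pf}
The bound for $W$ follows from \eqref{bianchi}, Lemma \ref{en0} and Gronwall's lemma.

Multiply \eqref{lapse} by the compactly supported function $(1-\eta-n)_+$, integrate, and let $\eta\to0$. This gives $\|\nabla n\|_2\ls\|k\|_2$. Next, since $\dv k=0$, equations \eqref{evol} and \eqref{gc} give
$$\partial_t|k|^2=-2\dv(k\cdot\nabla n)+2n\langle k,E\rangle+\Pi*k*k .$$
After integration against $\s^2$,
$$\frac{d}{dt}\|\s k\|_2^2\les\|\s k\|_2\big(\|\nabla n\|_2+\|\s E\|_2+P\|\s k\|_2\big)\les1+(1+P)\|\s k\|_2^2 .$$
This bounds $\|\s k\|_2$ and $\|\nabla n\|_2$.

For $V=k$ the commutator term in \eqref{hodge} equals
$$3\tr(\Ric\,k^2)-\tfrac12R|k|^2=3\tr(Ek^2)+|k|^4,$$
because $\tr k^4=\frac12|k|^4$ for a symmetric traceless $3\times3$ matrix. Integrating \eqref{hodge} against $\s^2$ and using Young's inequality, we obtain
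$$\int\s^2\big(|\nabla k|^2+|k|^4\big)\les\|\s W\|_2^2+\|k\|_2^2\les1 .$$
The two remaining bounds follow from Lemma \ref{prod} i) and \eqref{gc}.
\end{pf}

\begin{lem}\label{ell0}
For any tensor $V$, we have $\|V\|_{1,s}\les\|\dope V\|_{0,s+1}+\|V\|_{0,s}$.
\end{lem}
\begin{pf}
We may take $V$ real. Let $w=\phi_\lambda\s^{s+1}$, $x=\|w\nabla V\|_2$ and $y=\|V\|_{0,s}$. Then $|\nabla w|\les\s^s$, and $\|wV\|_6\les x+y$ by \eqref{sob}. By Proposition \ref{zero},
$$\int w^2|\Ric||V|^2\ls\|\s\Ric\|_2\,\|\s^{-1}wV\|_3\,\|wV\|_6\les y^{1/2}(x+y)^{3/2}.$$
Hence \eqref{hodge}, integrated against $w^2$, gives
$$x^2\les\|\dope V\|_{0,s+1}^2+xy+y^{1/2}(x+y)^{3/2}.$$
Use Young's inequality and let $\lambda\to\infty$.
\end{pf}

\subsection{Estimate for the first derivatives of the curvature :}\label{s:key}

The next statement takes the place of the parametrix and of the analysis of null cones.

\begin{thm}\label{key}
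We have $\|W\|_{1,1}\les1$, with a constant depending only on the initial data, on $t_1$ and on $\int_0^{t_1}P$.
\end{thm}

It is proved in Section \ref{s:two}, which relies only on Subsections \ref{s:basic} and \ref{s:hodge}.

\subsection{Estimates for higher derivatives :}\label{s:high}

\begin{lem}\label{ell}
We have $\|k\|_{2,0}+\|\Pi\|_{2,0}+\|\Ric\|_{1,1}\les1$. Moreover, for any $V$ and $m\ls2$,
\begin{equation}\label{ellm}
\|V\|_{m+1,s}\les\|\dope V\|_{m,s+1}+\|V\|_{0,s}.
\end{equation}
\end{lem}
\begin{pf}
The case $m=0$ of \eqref{ellm} is Lemma \ref{ell0}. By \eqref{comm}, the case $m$ follows from the case $m-1$, applied to $\nabla V$ and to $V$, as soon as
\begin{equation}\label{ricv}
\|\Ric*V\|_{m-1,s+2}\les\|V\|_{m,s}.
\end{equation}
Theorem \ref{key} gives $\|\s\Ric\|_3\les\|\s E\|_3+\|\s k\|_6^2\les1$, which proves \eqref{ricv} for $m=1$. Since $\dope k=(0,H)$, we deduce $\|k\|_{2,0}\les1$. By Lemma \ref{prod} ii) it follows that $\|k^2\|_{2,1}\les1$, so $\|\Ric\|_{1,1}\les1$. This in turn proves \eqref{ricv} for $m=2$.

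Finally $\dope\nabla n=(n|k|^2,0)$, and $\|n|k|^2\|_{1,1}\les(1+\|\nabla n\|_2)\|k^2\|_{2,1}\les1$. Thus $\|\nabla n\|_{2,0}\les1$, and $\|nk\|_{2,0}\les1$ by Lemma \ref{prod} iii).
\end{pf}

\begin{lem}\label{en}
Let $m\ls2$ and let $U$ solve \eqref{max}, with $\|U\|_{m,s-1}$ locally bounded in time. Then
$$\|U(t)\|_{m,s}\les\|U(0)\|_{m,s}+\int_0^t\big(\|F\|_{m,s}+\|U\|_{m,s-1}\big).$$
\end{lem}
\begin{pf}
The case $m=0$ is Lemma \ref{en0}. By \eqref{comm}, $\nabla U$ solves \eqref{max} with source
$$F_1=\nabla F+\Pi*\nabla U+\nabla\Pi*U+n\Ric*U.$$
Lemmas \ref{prod} and \ref{ell} give $\|F_1\|_{m-1,s+1}\les\|F\|_{m,s}+\|U\|_{m,s-1}$ for $m=1,2$. We conclude by induction.
\end{pf}

\begin{prop}\label{two}
We have $\|W\|_{2,1}+\|\Ric\|_{2,1}+\|k\|_{3,0}\les1$.
\end{prop}
\begin{pf}
The source in \eqref{bianchi} satisfies
\begin{equation}\label{piw}
\|\Pi*W\|_{2,2}\les\|\Pi\|_{2,0}\|W\|_{2,1}\les\|W\|_{2,1}.
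\end{equation}
Lemma \ref{en} with $(m,s)=(2,1)$ and Gronwall's lemma therefore bound $W$. The other two bounds follow from \eqref{gc} and \eqref{ellm}.
\end{pf}

\subsection{Estimate for $\|k\|_{3,1}$ :}\label{s:weight}

The weights in Theorem \ref{local} are unbalanced : $H=\curl k$ carries one more power of $\s$ than $E$. We cannot give this power to $E$, which decays like $Mr^{-3}$. We shall instead subtract from $E$ a time average of itself. This requires a comparison of the norms at different times.

\begin{lem}\label{time}
For any time dependent tensor $G$, we have $\big\|\int_0^tG\big\|_{2,s}\les\int_0^t\|G\|_{2,s}$, each norm being taken on its own leaf.
\end{lem}
\begin{pf}
It is enough to show that if $U$ does not depend on time and $\|U\|_{2,s}=1$ on one leaf, then $\|U\|_{2,s}\les1$ on all leaves. The metrics being equivalent, we have $\|\s^sU\|_2+\|\s^{s+1}U\|_\infty\les1$ on all leaves. By \eqref{comm},
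$$\partial_t\nabla U=\nabla\Pi*U,\qquad\partial_t\nabla^2U=\nabla^2\Pi*U+\nabla\Pi*\nabla U.$$
Since $\nabla\Pi$ is bounded in $L^2\cap L^3$, the first equation bounds $\s^{s+1}\nabla U$ in $L^2\cap L^3$. Since $\|\s\nabla^2\Pi\|_2+\|\s\nabla\Pi\|_6\les1$, the second then bounds $\s^{s+2}\nabla^2U$ in $L^2$.
\end{pf}

\begin{prop}\label{last}
We have $\|k\|_{3,1}\les1$, with a constant which may also depend on the solution over $[0,t_1/2]$.
\end{prop}
\begin{pf}
Fix a smooth function $\psi(t)\rs0$ of integral $1$, supported in $]0,t_1/2[$. By regularity, $\psi H$ and $(\partial_t\psi)H$ are bounded in $H_{2,2}$. Set
$$\chi=\int_0^t\psi n,\qquad Z=\int_0^t\psi nE,\qquad U=\chi W-Z.$$
Then $0\ls\chi\ls1$. Lemmas \ref{time} and \ref{prod} iii) give $\|\nabla\chi\|_{2,0}+\|Z\|_{2,1}+\|U\|_{2,1}\les1$.

Let $Y$ be the tensor $\curl Z-\psi H$ with its first index raised. The tensor $\e^{abc}$ is independent of $t$, and $\partial_tH=\curl(nE)+\Pi*W$ by \eqref{bianchi}. The terms $\psi\curl(nE)$ therefore cancel in $\partial_tY$, and
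$$\partial_tY=-(\partial_t\psi)H+\psi\,\Pi*W+\nabla(nk)*Z,\qquad Y(0)=0.$$
The right hand side is bounded in $H_{2,2}$, by \eqref{piw} and because $\|\nabla(nk)\|_{2,1}\les1$ by Proposition \ref{two}. Lemma \ref{time} now gives $\|\curl Z\|_{2,2}\les1$.

The tensor $U$ vanishes at $t=0$ and solves \eqref{max} with
$$F=\ii n\curl Z+\ii\psi nH+\chi\,\Pi*W+n\nabla\chi*W.$$
Each of these terms is bounded in $H_{2,2}$. By Lemma \ref{en} so is $U$, and so is its imaginary part $\chi H$.

For $t\rs t_1/2$ the function $\chi$ is independent of $t$, continuous and positive, and it tends to $1$ at infinity by dominated convergence. It is therefore bounded from below, and $\|H\|_{2,2}\les1$ by Lemma \ref{prod} iii). For $t\ls t_1/2$ the same bound holds by regularity. Finally \eqref{ellm} and Proposition \ref{zero} give $\|k\|_{3,1}\les\|H\|_{2,2}+\|\s k\|_2\les1$.
\end{pf}

{\it Remark :} The persistence of the extra weight for a short time is the delicate point of Theorem \ref{local}, and we have taken it from there. One may prefer to secure it by adding to that theorem the hypothesis that the Bach tensor $\curl(\Ric-\frac14Rg)=\curl E+k*\nabla k$ lies in $H_{1,3}$, as is required in the global theorem of \cite{ck}. Our proof covers this formulation too. Indeed $\curl W$ solves \eqref{max} with a source $\Pi*\nabla W+\nabla\Pi*W$ which is bounded in $H_{1,3}$. Lemma \ref{en} with $(m,s)=(1,3)$ then bounds the additional norm on $[0,t_1[$.

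\subsection{Conclusion :}\label{s:concl}

We now prove Theorem \ref{main}, without assuming regularity. Let $t_\star\ls t_1$ be the supremum of the times $t$ such that $N$ is bounded on $[0,t]$. Theorem \ref{local} shows that $t_\star>0$. The solution is regular on $[0,t_\star[$, so the preceding estimates apply on this interval. The leaves are complete, and by Subsection \ref{s:basic} and Propositions \ref{two} and \ref{last},
$$A=\sup_{0\ls t<t_\star}\big(I(g(t))+N(t)\big)<\infty .$$
Apply Theorem \ref{local} to a leaf $\Sigma_t$ with $t_\star-\tau(A)<t<t_\star$. We obtain a development with a normal maximal foliation which reaches past $t_\star$, and on which $N$ is bounded. By uniqueness it agrees with the given one wherever both are defined. If $t_\star<t_1$, this contradicts the definition of $t_\star$. Hence $t_\star=t_1$, and we have constructed the required extension. \hfill$\square$

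\section{The corrected energy :}\label{s:two}

In this section we prove Theorem \ref{key}. We write $X(t)=\|W\|_{1,1}$, which is locally bounded by regularity.

\subsection{Commuted Bianchi equations :}

The tensor $\bR'=\bD_\bT\bR$ is a Weyl field. Set $W'=[\bR']=E'+\ii H'$. Formulas \eqref{proj} and \eqref{weyl} for $\bU=\bR$ give
\begin{equation}\label{prime}
\partial_tW=nW'+\Pi*W,\qquad W'=\ii\curl W+k*W,\qquad|\bD\bR|\les|\nabla W|+|k||W|.
\end{equation}
Since $\bR$ is divergence free,
$$\bD^\alpha\bR'_{\alpha\beta\gamma\delta}=\bD^\alpha\bT^\mu\,\bD_\mu\bR_{\alpha\beta\gamma\delta}+\bK_{\beta\gamma\delta},\qquad\bK_{\beta\gamma\delta}=\bT^\mu[\bD^\alpha,\bD_\mu]\bR_{\alpha\beta\gamma\delta}.$$
By the Ricci identity, $\bK$ is a fixed linear combination of metric contractions of $\bT\otimes\bR\otimes\bR$. No second derivative of $\bT$ appears.

Now take $\bU=\bR'$ in \eqref{proj} and \eqref{weyl}. We find that $W'$ solves \eqref{max} with source
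$$F_{ab}=-n\big(\bK_{a0b}+\tfrac{\ii}{2}\e_{bcd}\bK_{acd}\big)+O(P|\bD\bR|).$$
The identity \eqref{enid} becomes
\begin{equation}\label{enprime}
\partial_t|W'|^2=2\dv(nE'\times H')+n\,\mathcal C+O\big(P|\bD\bR|^2\big),
\end{equation}
where
\begin{equation}\label{cubic}
\mathcal C=-2\bR'_{0a0b}\bK_{a0b}-\bR'_{0acd}\bK_{acd}.
\end{equation}

\subsection{Structure of the cubic term :}

\begin{lem}\label{alg}
There are universal real constants $c_1,c_2,c_3$ such that
$$\mathcal C=c_1\tr(E^2E')+c_2\tr(EHH')+c_3\tr(H^2E').$$
\end{lem}
\begin{pf}
Formula \eqref{cubic} defines a universal polynomial in four symmetric traceless matrices, quadratic in $(E,H)$ and linear in $(E',H')$. Its value does not depend on the orthonormal frame $e_1,e_2,e_3$. In particular it is invariant under simultaneous conjugation by $SO(3)$.

An $SO(3)$-invariant trilinear form on symmetric traceless matrices is a multiple of $\tr(A_1A_2A_3)$. Indeed $-\mathrm{Id}$ acts trivially by conjugation, so the form is $O(3)$-invariant. It is then a combination of complete contractions \cite{we}, and any contraction other than $\tr(A_1A_2A_3)$ contains a factor $\tr A_j=0$.

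By polarization, $\mathcal C$ is thus a combination of the three terms of the statement and of
$$\tr(E^2H'),\qquad\tr(EHE'),\qquad\tr(H^2H').$$
Reversing the orientation of the leaf leaves \eqref{cubic}, $E$ and $E'$ unchanged, and changes the signs of $H$ and $H'$. Hence these last three terms do not occur.
\end{pf}

The values of the constants play no role. Define
$$q=\frac{c_1}{3}\tr E^3+\frac{c_2}{2}\tr(EH^2).$$
The first equation of \eqref{prime} gives
$$\partial_tq=n\,\mathcal C+\Big(\frac{c_2}{2}-c_3\Big)n\tr(H^2E')+O\big(P|W|^3\big).$$
Subtracting this from \eqref{enprime}, we obtain the identity on which the proof rests :
\begin{equation}\label{corr}
\partial_t\big(|W'|^2-q\big)=2\dv(nE'\times H')+O\Big(P|\bD\bR|^2+P|W|^3+n|H|^2|\bD\bR|\Big).
\end{equation}

\subsection{Error terms :}

\begin{lem}\label{err}
We have
\begin{align}
\big\|\s^2|k||W|\big\|_2&\les X^{1/2},\label{e1}\\
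\int\s^4|W|^3&\les X^{3/2},\label{e2}\\
\|\s^2\bD\bR\|_2&\les1+X\les1+\|\s^2W'\|_2,\label{e3}\\
\big\|n\s^2|H|^2\big\|_2&\les P\,(1+X).\label{e4}
\end{align}
\end{lem}
\begin{pf}
We know that $\|\s W\|_2+\|\s k\|_6\les1$ by Proposition \ref{zero}, and that $\|\s^2W\|_6\les X$ by Lemma \ref{prod}. Since $\s\rs1$, H\"older's inequality gives
$$\big\|\s^2|k||W|\big\|_2\ls\|\s k\|_6\|\s W\|_2^{1/2}\|\s^2W\|_6^{1/2},\qquad\int\s^4|W|^3\ls\|\s W\|_2^{3/2}\|\s^2W\|_6^{3/2}.$$
This proves \eqref{e1} and \eqref{e2}.

The first half of \eqref{e3} follows from \eqref{prime} and \eqref{e1}. For the second half, \eqref{bianchi} and \eqref{prime} give $|\dope W|\les|W'|+|k||W|$. Lemma \ref{ell0} then yields $X\les\|\s^2W'\|_2+X^{1/2}+1$, and the term $X^{1/2}$ is absorbed.

Let $L$ be the left hand side of \eqref{e4}, which is finite by regularity. We replace one factor $H$ by $\curl k$ and integrate by parts :
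\begin{align*}
L^2&=\int\big\langle n^2\s^4|H|^2H,\curl k\big\rangle=\int\big\langle\curl(n^2\s^4|H|^2H),k\big\rangle\\
&\les\int n\s^2|H|^2\Big(|nk|\big(\s^2|\nabla H|+\s|H|\big)+|\nabla n|\,\s^2|k||H|\Big)\\
&\les L\,P\,\big(X+X^{1/2}\big).
\end{align*}
The last step uses the Cauchy-Schwarz inequality and \eqref{e1}. This proves \eqref{e4}.
\end{pf}

\subsection{Closure of the estimate :}

The corrected energy is
$$\mathcal E(t)=\int_{\Sigma_t}\s^4\big(|W'|^2-q\big).$$
Since $|q|\les|W|^3$, estimates \eqref{e2} and \eqref{e3} give $X^2\ls C\mathcal E+C'(X^{3/2}+1)$. By Young's inequality, with new constants,
\begin{equation}\label{coer}
X^2\ls C\mathcal E+C'.
\end{equation}
Multiply \eqref{corr} by $\s^4$ and integrate over $[0,t]\times\Sigma$. On each leaf the divergence contributes $O(\int\s^3|W'|^2)=O(1+X^2)$. By Lemma \ref{err} the three error terms contribute $O(P(1+X^2))$. Therefore
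$$\mathcal E(t)\ls\mathcal E(0)+C\int_0^t(1+P)(1+X^2).$$
Together with \eqref{coer} and $|\mathcal E(0)|\les1+X(0)^2$, this gives
$$1+X(t)^2\les1+X(0)^2+\int_0^t(1+P)(1+X^2).$$
As $1+P$ is integrable on $[0,t_1[$, Gronwall's lemma bounds $X$. This proves Theorem \ref{key}, and completes the proof of Theorems \ref{main} and \ref{parl}. \hfill$\square$

\end{document}
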